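\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\sN}{\mathsf N}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sfl}{\operatorname{sf}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

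\title[Generic energy continuity of the Lyapunov exponent]{Generic Energy Continuity of the Lyapunov Exponent for Quasiperiodic Schr\"odinger Operators with Continuous Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, over every minimal translation of a torus of any dimension, the Lyapunov exponent of a generic continuous potential is continuous in the energy and vanishes at every point of the spectrum. The Bochi--Ma\~n\'e dichotomy therefore holds at all energies simultaneously. The spectrum has logarithmic capacity one and Hausdorff dimension zero. In particular, zero-measure spectrum is generic among quasiperiodic potentials, which answers questions of Avila--Damanik--Zhang, Damanik--Lenz, and Chaika--Damanik--Fillman--Gohlke. The proof removes the jumps of a sampling function by small perturbations whose gap eigenvalues are exactly independent of the phase.
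\end{abstract}

\maketitle

\section{Introduction and main result}

Let $d\ge1$ and $\alpha\in\R^d$, with $1,\alpha_1,\dots,\alpha_d$ rationally independent. A potential $v\in C(\T^d,\R)$ and a phase $x\in\T^d$ determine the operator
\[
(H_{v,x}\psi)(n)=\psi(n+1)+\psi(n-1)+v(x+n\alpha)\psi(n)
\]
on $\ell^2(\Z)$. Its spectrum $\Sigma_v$ is independent of $x$. The transfer matrices and the Lyapunov exponent are
\[
A^{(n)}_{v,E}(x)=\prod_{k=n-1}^{0}\begin{pmatrix}E-v(x+k\alpha)&-1\\1&0\end{pmatrix},
\qquad
L_v(E)=\inf_{n\ge1}\frac1n\int_{\T^d}\log\|A^{(n)}_{v,E}(x)\|\,dx .
\]
The function $L_v$ is upper semicontinuous and nonnegative, and it is positive and real analytic off $\Sigma_v$. It can thus jump only at \emph{nonuniformly hyperbolic} energies, that is, at points of $\Sigma_v$ where $L_v>0$.

Xu and Zhang \cite{XZ} recently showed that such jumps do occur for certain Gevrey potentials. We ask whether they are typical when the potential is only assumed to be continuous. The answer is that a typical potential has no nonuniformly hyperbolic energy at all.

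\begin{theorem}\label{thm}
For every $d$ and $\alpha$ as above, there is a dense $G_\delta$ set $\mathcal G\subset C(\T^d,\R)$ such that each $v\in\mathcal G$ has the following properties.
\begin{enumerate}
\item The function $E\mapsto L_v(E)$ is continuous, and $\Sigma_v=\{E:L_v(E)=0\}$.
\item For every $E\in\R$, $\frac1n\log\|A^{(n)}_{v,E}(x)\|\to L_v(E)$ uniformly in $x$.
\item The spectrum $\Sigma_v$ has Hausdorff dimension zero.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For $v\in\mathcal G$, the spectrum has logarithmic capacity one, $L_v$ is its Green function, and the density of states is its equilibrium measure. For generic $v$, one has $\lambda v\in\mathcal G$ for every nonzero rational coupling $\lambda$.
\end{corollary}

No arithmetic condition and no bound on the size of $v$ are imposed. For instance, $\lambda\cos2\pi x$ is a uniform limit of potentials satisfying (1)--(3), although its exponent is at least $\log(\lambda/2)$ at every energy \cite{Her}. The theorem concerns the uniform topology. We make no claim about the Gevrey range left open in \cite{XZ}.

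\subsection*{Context and related results}

Continuity in the energy holds for analytic potentials, by Bourgain--Jitomirskaya \cite{BJ} for $d=1$ and Bourgain \cite{Bou} in general. For one Diophantine frequency it extends to Gevrey classes of index below two \cite{CGYZ}. Wang and You \cite{WY} found discontinuities with respect to the cocycle in the smooth topology. The fixed-potential examples of \cite{XZ} have Gevrey index above $1+\tau$, where $\tau$ is the Diophantine exponent.

In the continuous category, the Bochi--Ma\~n\'e theorem \cite{Boc} and its uniform version \cite{AB} say that a generic cocycle is uniformly hyperbolic or has zero exponent. For Schr\"odinger cocycles, arguments of this type treat one energy at a time; see \cite{BDJ}. They give a vanishing exponent on a residual subset of the spectrum of a generic potential. On the other hand, Avila and Damanik \cite{AD} proved that a generic potential has positive exponent at almost every energy, and observed that the two statements are compatible because $L_v$ may be discontinuous. Theorem~\ref{thm} shows that generically it is not. The same authors later showed that potentials with a smooth, everywhere positive exponent are dense \cite{AD2}, so the complement of $\mathcal G$ is dense as well.

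Generic Cantor spectrum is due to Avila--Bochi--Damanik \cite{ABD}. For $d=1$, Avila--Damanik--Zhang \cite{ADZ} proved generic singularity of the density of states and left open whether the spectrum generically has measure zero. The result closest to ours is that of Damanik and Lenz \cite{DL2}. They obtain generic absence of nonuniform hyperbolicity, and generic zero measure, over aperiodic subshifts satisfying Boshernitzan's condition, and they restate the zero-measure problem for quasiperiodic potentials \cite[Remark (d) after Corollary 1.7]{DL2}. For $d\ge2$, Chaika--Damanik--Fillman--Gohlke \cite{CDFG} asked whether even one continuous potential has zero-measure spectrum. They constructed discontinuous examples for almost every $\alpha\in\T^2$. For limit-periodic potentials, thin spectra go back to Avila \cite{Av}.

The proofs in \cite{DL2,Av} use a totally disconnected base, on which locally constant functions are dense. On a torus, a step function has to be made continuous. As the phase crosses a smoothed jump, eigenvalues sweep through the gaps and add whole intervals to the spectrum. This is the difficulty we overcome.

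\subsection*{Strategy of the proof}

In \cite{XZ}, one resonance is made exact on a plateau of phases, which lowers the exponent at one energy. We make all the relevant eigenvalues exactly independent of the phase.

\smallskip
\noindent\textbf{1. A discontinuous model.}
We cut the torus along hyperplanes and approximate $v$ by a step function with thin spectrum and a small exponent on it (Section~\ref{s:init}). As in \cite{CDFG}, this uses a substitutive subshift and the theorem of \cite{DL1}. The cuts are then removed one coordinate at a time.

\smallskip
\noindent\textbf{2. An exact local inverse problem.}
Widely spaced small bumps, each carrying one gap eigenvalue, behave like a Jacobi matrix in a narrow energy window (Section~\ref{s:loc}). We show that the spectral measure of this array in the window can be prescribed exactly (Section~\ref{s:inv}).

\smallskip
\noindent\textbf{3. Freezing the eigenvalues.}
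Attached to a smoothed jump, such an array replaces the eigenvalues that sweep through its window by finitely many fixed ones. It creates new sweeping eigenvalues, but only closer to the spectrum of the background. The windows have a fixed width, so finitely many arrays freeze the required part of every gap (Section~\ref{s:step}).

\smallskip
\noindent\textbf{4. A lattice of absorbers.}
We place copies of the resulting perturbation on a sparse lattice that moves with the phase, so that one copy is present whenever the orbit meets the cut. The copies resonate at each fixed eigenvalue and cancel the hyperbolic growth there (Section~\ref{s:end}).

\section{Cut tori and admissible potentials}

For a bounded sequence $V\colon\Z\to\R$, let $H_V$ be the Schr\"odinger operator and $A^{(n)}_{V,E}$ its transfer matrix. A \emph{hull} is a uniformly bounded, shift-invariant set $\cV$ of sequences that is compact in the product topology. Put
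\[
\Sigma(\cV)=\bigcup_{V\in\cV}\sigma(H_V),\qquad
L(\cV,E)=\inf_n\frac1n\log\sup_{V\in\cV}\|A^{(n)}_{V,E}\|.
\]
If $w$ is a continuous function on a minimal, uniquely ergodic system $(X,T)$, we write $w_x(n)=w(T^nx)$, and $\Sigma_w$, $L_w$ for the spectrum and exponent. We use the following standard facts; see \cite{DF,Tes}.

\begin{enumerate}[label=(S\arabic*)]
\item $E\notin\Sigma(\cV)$ if and only if $\|A^{(n)}_{V,E}\|$ grows exponentially, uniformly in $V\in\cV$. This fails exactly when some $V\in\cV$ has a nonzero bounded solution at $E$.
\item For the hull of $w$, $L(\cV,E)=L_w(E)$ \cite{Fur}. Off $\Sigma_w$, the convergence to $L_w$ is uniform in the phase and locally uniform in $E$.
\item Say that hulls $\cV_k$ with a common bound \emph{converge into} $\cV$ if they eventually lie in every neighborhood of $\cV$. Then $\Sigma(\cV_k)$ eventually lies in every neighborhood of $\Sigma(\cV)$. If $L(\cV,\cdot)<\eta$ on a compact set, a single $n$ witnesses this, so the inequality passes to $\cV_k$ for large $k$.
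\item If $0\le q\le\beta$, then $\sigma(H_{V+q})\subset\sigma(H_V)+[0,\beta]$. If $(e,e')$ is a gap of $H_V$ longer than $\beta$, the largest point of $\sigma(H_{V+q})$ below $e'$ is nondecreasing in $q$.
\item Suppose $V'-V$ tends to zero at infinity and $E$ lies in both resolvent sets. The \emph{spectral flow} $\sfl_E(V,V')$ is the signed number of eigenvalues crossing $E$ along the segment from $V$ to $V'$. It is locally constant in $E$, and in $(V,V')$ for the uniform norm. If $V'-V$ is supported in a finite interval, it counts the signed crossings of the lines of solutions decaying at $-\infty$ and at $+\infty$. It is then a locally constant function of $V'-V$ and of the Green function of $H_V$ on that interval.
\end{enumerate}

Let $\widehat\T_l$ be the circle with each point $\xi\in\Z\alpha_l$ split into two points $\xi^-<\xi^+$. For $0\le i\le d$, set
\[
X_i=\T^i\times\widehat\T_{i+1}\times\dots\times\widehat\T_d .
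\]
Translation by $\alpha$ lifts to a minimal, uniquely ergodic homeomorphism $T$ of $X_i$. The space $X_0$ is a Cantor set, and $X_d=\T^d$. Functions on $\T^d$ are regarded as functions on each $X_i$.

A \emph{cut pair} consists of two points $x^\pm\in X_i$ whose $l$-th coordinates are $0^\pm$ for some $l>i$, and whose other coordinates agree. The distance from $T^nx^-$ to $T^nx^+$ tends to zero as $|n|\to\infty$, uniformly over cut pairs.

\begin{definition}
Let $0<\eta<1$. A function $w\in C(X_i,\R)$ is \emph{$\eta$-admissible} if there is a finite union $U\supset\Sigma_w$ of bounded open intervals such that
\begin{enumerate}[label=(A\arabic*)]
\item $\overline U$ is covered by open intervals $J_k$ with $\sum_k|J_k|^\eta<\eta$;
\item $L_w<\eta$ on $\overline U$;
\item $\sfl_E(w_{x^-},w_{x^+})=0$ for every cut pair and every $E\notin U$.
\end{enumerate}
\end{definition}

Admissibility is an open condition, by (S3) and (S5). Condition (A3) is void for $i=d$. For $i<d$, it excludes gaps that would be forced to close when the cuts are removed. Theorem~\ref{thm} follows from the next two statements, in which $v\in C(\T^d,\R)$ and $\eps>0$ are arbitrary.

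\begin{proposition}\label{p:init}
There is an $\eta$-admissible $w\in C(X_0,\R)$ with $\|w-v\|_\infty<\eps$.
\end{proposition}

\begin{proposition}\label{p:cut}
If $w\in C(X_{i-1},\R)$ is $\eta$-admissible and $\|w-v\|_\infty<\eps$, there is an $\eta$-admissible $w'\in C(X_i,\R)$ with $\|w'-v\|_\infty<7\eps$.
\end{proposition}

\section{A local inverse problem for continued fractions}\label{s:inv}

Write $\widehat\sigma(z)=\int(x-z)^{-1}d\sigma(x)$ and $\D_r=\{|z|<r\}$. All meromorphic functions in this section commute with complex conjugation. Fix $R_0=10^3$ and $I=[-\frac34,-\frac12]$. Two small absolute constants, first $a_0$ and then $\delta$, are chosen in the proofs. Implied constants may depend on $a_0$ but not on $\delta$. Let $\cU=[a_0,6]\times[-3,3]$, with points $u=(a,b)$, and let $\cU_\C$ be its $a_0/2$-neighborhood in $\C^2$.

\begin{definition}
Let $\Omega\subset\C$ be a bounded symmetric open set containing $\overline{\D}_{R_1}$, where $R_1\ge1/\delta$. A \emph{chain} on $\Omega$ is a sequence of M\"obius maps $m\mapsto\Psi_n(z,u;m)$, holomorphic in $(z,u)\in\Omega\times\cU_\C$ and real for real arguments, such that
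\begin{enumerate}[label=(C\arabic*)]
\item for $|z|\le R_1$,
\[
\Psi_n=\kappa_n+\frac{P_n}{Q_n-m},\qquad |\kappa_n|,\ |P_n-a|,\ |Q_n-b+z|\le\delta;
\]
\item $|\Psi_n|\le\delta$ for $|z|\ge R_1$ and $|m|\le2$.
\end{enumerate}
\end{definition}

For $|z|\ge R_0/2$, each $\Psi_n$ maps $\overline\D_2$ into $\overline\D_{1/2}$ and so contracts $\overline\D_1$. Given \emph{controls} $\mathbf u=(u_n)_{n\ge1}$ in $\cU$, the recursion
\[
m_{n-1}=\Psi_n(z,u_n;m_n)
\]
therefore has a unique solution with $|m_n|\le1$ on $\Omega\setminus\D_{R_0/2}$. It is the uniform limit of the truncated fractions.

Split $m_n=m_n^-+m_n^+$, where $m_n^+$ is holomorphic on $\Omega$, and $m_n^-$ is holomorphic for $|z|>R_0/2$ and vanishes at infinity. For $|z|\ge R_1$, both $m_n$ and $m_n^-$ are $O(\delta)$. By the maximum principle, $m_n^+=O(\delta)$ on $\Omega$.

Let $\mathcal M$ be the set of positive measures on $[-2,2]$ that have mass at most $1$ and dominate $\frac1{10}\,dx$ on $I$.

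\begin{proposition}\label{p:inv}
For every chain and every $\sigma\in\mathcal M$, there are unique controls with $m_0^-=\widehat\sigma$. They depend continuously on $\sigma$ and on the chain, in the product topology. The function $\mathcal H(\sigma):=m_0^+$ satisfies
\begin{equation}\label{e:lip}
\sup_\Omega|\mathcal H(\sigma)|\le\tfrac18,\qquad
\sup_\Omega|\mathcal H(\sigma)-\mathcal H(\sigma')|\le\sup_{|z|=R_0}|\widehat\sigma-\widehat{\sigma'}|.
\end{equation}
Moreover, $m_n^-=\widehat\sigma_n$ for a positive measure $\sigma_n$ of mass at least $2a_0$, supported in the convex hull of $\supp\sigma_{n-1}$.
\end{proposition}

\begin{proof}
\emph{Step 1: Uniqueness.}
Compare two control sequences. Put $\Delta_n=m_n-m_n'$ and
\[
\mathfrak s_n=\sup_{|z|=R_0}|\Delta_n^-|,\qquad \mathfrak h_n=\sup_\Omega|\Delta_n^+|.
\]
On $|z|=R_0$ we have $m_n=Q_n-P_n/(m_{n-1}-\kappa_n)$, with denominator bounded below. By (C1) and Cauchy's estimates in $u$,
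\[
\Delta_n=(b_n-b_n')-\frac{a_n-a_n'}{a_n}\,(b_n-z-m_n^-)
+O\bigl(\delta|u_n-u_n'|+\mathfrak s_{n-1}+\mathfrak h_{n-1}\bigr).
\]
Taking the Fourier coefficients of orders $0$ and $1$ gives
\begin{equation}\label{e:fwd}
|u_n-u_n'|+\mathfrak s_n\le C(\mathfrak s_{n-1}+\mathfrak h_{n-1}+\mathfrak h_n),
\end{equation}
where we take $C\ge1$. For $|z|\ge R_1$, (C2) gives $\Delta_{n-1}=O(\delta)(|u_n-u_n'|+\mathfrak s_n+\mathfrak h_n)$, while $\Delta_{n-1}^-=O(\delta)\mathfrak s_{n-1}$. The maximum principle and \eqref{e:fwd} yield
\[
\mathfrak h_{n-1}\le O(\delta)(\mathfrak s_{n-1}+\mathfrak h_{n-1}+\mathfrak h_n).
\]
For small $\delta$, these inequalities show that $\mathfrak s_{n-1}\le2C\mathfrak h_{n-1}$ implies $\mathfrak h_n\ge2\mathfrak h_{n-1}$ and $\mathfrak s_n\le2C\mathfrak h_n$. Since $\mathfrak h_n$ is bounded, it follows that $2C\mathfrak h_n\le\mathfrak s_n$ for all $n$. This proves \eqref{e:lip}. Together with \eqref{e:fwd}, it shows that $\mathfrak s_0=0$ forces $\mathbf u=\mathbf u'$. Once existence is known, continuity follows from uniqueness and compactness.

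\smallskip
\emph{Step 2: A forward recursion.}
Fix arbitrary controls $\mathbf u$. Set $k_n=m_n^+-\kappa_{n+1}=O(\delta)$, $Q_n^*=Q_n-\kappa_{n+1}$ and $f_n^{\mathbf u}=m_n^-+k_n$, so that
\begin{equation}\label{e:frac}
f^{\mathbf u}_{n-1}=P_n/(Q_n^*-f_n^{\mathbf u}).
\end{equation}
We construct measures $\sigma_n$ and new controls $\tilde u_n$, starting from $\sigma_0=\sigma$. Write $f_n=\widehat\sigma_n+k_n$. Suppose $\sigma_{n-1}$ is supported in $[-2,2]$, with mass $\mu\in[2a_0,5]$ and mean $\bar x$.

Since $k_{n-1}=O(\delta)$, the function $f_{n-1}$ has positive imaginary part in the upper half of $\D_{4R_0}$. It has no real zero in this disc outside the convex hull of $\supp\sigma_{n-1}$. As $P_n>0$ on the real axis,
\[
-\frac{P_n}{a_nf_{n-1}}=\widehat\nu_n+r_n,
\]
where $\nu_n\ge0$ is supported in that convex hull and $r_n$ is holomorphic. Now $-1/\widehat\sigma_{n-1}$ is the sum of $(z-\bar x)/\mu$ and the transform of a measure of mass at most $4/\mu$. Comparing the two functions on circles gives
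\[
r_n=(z-\bar x)/\mu+O(\delta)\ \text{ on }\D_{3R_0},\qquad \nu_n(\R)\le4/\mu+O(\delta).
\]
Define $\tilde u_n=(\tilde a_n,\tilde b_n)$ by requiring that $\widetilde Q_n:=k_n-\tilde a_nr_n$ and $Q_n^*+\tilde b_n-b_n$ have the same value and derivative at $z=0$. Put $\sigma_n=\tilde a_n\nu_n$ and $\widetilde P_n=\tilde a_nP_n/a_n$. Then
\[
f_{n-1}=\frac{\widetilde P_n}{\widetilde Q_n-f_n},\qquad
\widetilde P_n=\tilde a_n+O(\delta),\qquad \widetilde Q_n=\tilde b_n-z+O(\delta),
\]
and $\tilde u_n=(\mu,\bar x)+O(\delta)\in\cU$. Also $\sigma_n(\R)\le5$. To continue the recursion, we need $\sigma_n(\R)\ge2a_0$.

\smallskip
\emph{Step 3: The lower bound.}
This is a quantitative form of the fact that absolutely continuous spectrum keeps the off-diagonal entries of a Jacobi matrix away from zero \cite{Dom}. Let $\mathcal N$ be the class of functions $\widehat\nu+k$ on $\D_{2R_0}$ such that $\nu\ge0$ is supported in $[-R_0,R_0]$, $k$ is holomorphic, and $|\widehat\nu+k|\le1$ for $R_0<|z|<2R_0$.

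For $f\in\mathcal N$, Cauchy's estimates give $|k'|\le\frac14$ on $\D_{5R_0/4}$. Hence $\Im(f-\widetilde Q_l)>0$ in the upper half of that disc. It follows that $1/(\widetilde Q_l-f)$ and $\widetilde P_{l'}/(\widetilde Q_l-f)$ belong to $\mathcal N$, for all $l,l'\le n$.

Let $\Phi$ be the composition of the maps $f\mapsto\widetilde P_l/(\widetilde Q_l-f)$, $1\le l\le n$, so that $f_0=\Phi(f_n)$. Its pole $\ell_n$ obeys $\ell_1=\widetilde Q_1$ and $\ell_l=\widetilde Q_l-\widetilde P_l/\ell_{l-1}$. Thus $\Phi(0)$, $\Phi(\infty)$ and $1/\ell_n$ are meromorphic members of $\mathcal N$, and
\[
f_0=\Phi(0)+\bigl(\Phi(0)-\Phi(\infty)\bigr)\frac{f_n/\ell_n}{1-f_n/\ell_n}.
\]
Suppose $\sigma_n(\R)<2a_0$. By the weak-$L^1$ bound for Cauchy transforms, there is an absolute constant $C_1$, independent of $a_0$, such that the boundary values satisfy
\[
|\Phi(0)|,\ |\Phi(\infty)|,\ |1/\ell_n|\le C_1,\qquad |f_n|\le3C_1a_0
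\]
on a subset of $I$ of positive measure. There $\Phi(0)$ is real, so $\Im f_0\le12C_1^3a_0$. For small $a_0$, this contradicts $\Im f_0\ge\pi/10$.

\smallskip
\emph{Step 4: The fixed point.}
The map $\mathbf u\mapsto\tilde{\mathbf u}$ is continuous on $\cU^{\mathbb N}$, so it has a fixed point by the Schauder--Tychonoff theorem. There $\widetilde P_n=P_n$, and $\widetilde Q_n-Q_n^*$ vanishes to second order at $0$. Put $\Delta_n=f_n-f_n^{\mathbf u}=\widehat\sigma_n-m_n^-$. Subtracting the two recursions gives
\[
\frac{a_nP_n}{z^2f_{n-1}f^{\mathbf u}_{n-1}}\,\Delta_{n-1}=\frac{a_n}{z^2}\,\Delta_n+(\text{a function holomorphic in }\D_{2R_0}).
\]
On $|z|=R_0$, the factor on the left is within $\frac14$ of $1$. Projecting onto negative powers in $L^2$ of this circle, we get $\|\Delta_{n-1}\|\le8R_0^{-2}\|\Delta_n\|$. Since these norms are bounded, all $\Delta_n$ vanish.
\end{proof}

The infinite fraction can be truncated wherever the measure is discrete.

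\begin{lemma}\label{l:trunc}
Let a chain and $\sigma\in\mathcal M$ depend continuously on a parameter $s$ in a compact space, and use the controls of Proposition~\ref{p:inv}. Suppose that on $\D_{R_0}\cap\{\Re z>-\frac14\}$ the function $m_0$ is meromorphic, and jointly continuous in $(s,z)$ with values in the Riemann sphere.

Let $m_0^N$ be the fraction obtained by replacing $m_N$ with a holomorphic function bounded by $\delta$ on $\Omega$. Then $m_0^N\to m_0$ in the spherical metric, uniformly in $s$ and locally uniformly on $\Omega\cap(\{\Re z>-\frac18\}\cup\{|z|>R_0/2\})$.
\end{lemma}

\begin{proof}
Use \eqref{e:frac}, with $f_n=f_n^{\mathbf u}$. Fix $s$, and choose $x\in(-\frac14,-\frac18)$ that is not a zero or pole of any $f_n$. The poles of $f_n$ are the zeros of $f_{n-1}$. The latter function increases between its poles and is negative to the right of $\supp\sigma_{n-1}$. Hence the finite number of poles in $(x,R_0]$ drops by one from $f_{n-1}$ to $f_n$ if $f_{n-1}(x)>0$, and is unchanged otherwise. So $f_n(x)<0$ for all $n$ beyond some $n_1$.

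For these $n$, the number $A_n=f_n(x)-Q_n^*(x)$ lies in $(0,5]$, and $f_{n-1}(x)=-P_n(x)/A_n\le-a_0/6$. We claim that the truncated functions satisfy
\[
f_n(x)\le f_n^N(z)<\infty\qquad(x\le z\le R_0,\ n_1\le n\le N).
\]
For $n=N$, this holds because $f_N^N=O(\delta)$. If it holds for $n$, then
\[
0<-f^N_{n-1}(z)\le\frac{P_n(x)\,(1+O(\delta)(z-x))}{A_n+\frac12(z-x)}\le-f_{n-1}(x),
\]
which proves the claim.

The functions $f^N_{n_1}$ belong to $\mathcal N$, have no poles in $[x,R_0]$, and converge to $f_{n_1}$ on the annulus. By Vitali's theorem, they converge locally uniformly for $\Re z>x$. In particular, $f_{n_1}$ has no pole in $[-\frac18,2]$.

The last property is open in $s$, and it passes to larger indices because the supports shrink. By compactness, one index $n_1$ works for all $s$. The argument above then applies with $x=-\frac18$, uniformly in $s$. Composing with the first $n_1$ M\"obius maps finishes the proof.
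\end{proof}

\section{Localized potential perturbations}\label{s:loc}

In Sections~\ref{s:loc}, \ref{s:step} and~\ref{s:end}, we fix the data of Proposition~\ref{p:cut}. Write $X=X_{i-1}=\widehat\T_i\times Y$, $x=(\xi,\omega)$, $x^\pm_\omega=(0^\pm,\omega)$ and $L=L_w$. After a small perturbation of $w$, we may assume that $w_{x^+}-w_{x^-}$ is supported in a fixed interval $[-n_0,n_0]$ for all cut pairs. Note that $|w_{x^+}-w_{x^-}|\le2\eps$.

Choose $\varrho<\eps/10$ so that $U$ contains the $3\varrho$-neighborhood of $\Sigma_w$. Let $(e_j,e_j')$, $1\le j<J$, be the bounded gaps of $\Sigma_w$ that are not contained in $U$. Put $e_J=\max\Sigma_w$ and $e_J'=e_J+9\eps$. By (A3) and (S5), the spectral flow across cut pairs vanishes in all these gaps. By the Thouless formula, $L$ is analytic and strictly concave on each of them.

For $E\notin\Sigma_w$, let $\psi^\pm$ be solutions of $H_{w_x}\psi=E\psi$ decaying at $\pm\infty$. Normalize them so that the Green function is $G(n,k)=\psi^-(n)\psi^+(k)$ for $n\le k$.

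Perturbations will be placed at \emph{real} positions $y$. Every family indexed by $(x,y)$ is understood to be equivariant under $(x,y)\mapsto(Tx,y-1)$. Put
\[
\langle\phi,\psi\rangle_y=\sum_n(2-|n-y|)_+\,\phi(n)\psi(n),\qquad \sN(y)=\langle\psi^+,\psi^+\rangle_y .
\]
For $E$ in a small complex neighborhood of a compact subset of $\R\setminus\Sigma_w$, the number $|\sN(y)|$ is comparable to the squared size of $\psi^+$ near $y$. By (S2),
\begin{equation}\label{e:N}
|\sN(y')/\sN(y)|=e^{-2L(E)(y'-y)+o(|y'-y|)}
\end{equation}
uniformly. The analogous statement holds for $\psi^-$. We will use the following consequence twice: \emph{if the numbers $L(E_k)$ are distinct, the squares of solutions decaying at the same end, at the energies $E_k$, are linearly independent on that half-line.}

\subsection{Separating the gaps}

For $0\le p<\varrho$, let $e_j(p)$ be the largest point of $\Sigma_{w+p}$ below $e_j'$.

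\begin{lemma}\label{l:tie}
There are $p_j\in C(X)$ with $0\le p_j<\varrho/2$, and energies $E_j\in(e_j,e_j+\varrho)$ with $L'(E_j)\ne0$, such that
\[
e_j(p_k)<E_j<e_j(p_j)\qquad(k\ne j).
\]
\end{lemma}

\begin{proof}
There is $\beta\in(0,\varrho/4)$ for which the numbers $L(e_j+\beta)$ are distinct. Otherwise, by analytic continuation, the Stieltjes transform of the density of states would be periodic, which contradicts its decay at infinity.

Fix $x_0\in X$ and let $q=\beta\mathbf 1_{[-N,N]}$. By (S4) and strong convergence, the top eigenvalue $\lambda_j(q)$ of $H_{w_{x_0}+q}$ in the $j$-th gap tends to $e_j+\beta$ as $N\to\infty$. For large $N$, the squares of the normalized eigenfunctions $\phi_j$ are therefore independent. Choose finitely supported $r_k$ with $\sum_nr_k(n)\phi_j(n)^2=\delta_{jk}$, and set
\[
q_k=q+\tau\Bigl(r_k+\sum_l|r_l|\Bigr)\ge0.
\]
For small $\tau>0$, first-order perturbation theory gives $\lambda_j(q_j)>\lambda_j(q_k)>e_j$ for $k\ne j$.

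Let $p_k(x)=\sum_nq_k(n)\chi(T^{-n}x)$, where $\chi\colon X\to[0,1]$ is continuous, $\chi(x_0)=1$, and the support of $\chi$ shrinks to $x_0$. The hull of $w+p_k$ converges into the hull generated by the sequences $w_{x_0}+\theta q_k$, $0\le\theta\le1$. Also $(w+p_k)_{x_0}\to w_{x_0}+q_k$ pointwise. By (S3), (S4) and strong convergence, $e_j(p_k)\to\lambda_j(q_k)$. The energies $E_j$ can now be chosen.
\end{proof}

Set $K^0=\bigcup_j[E_j,e_j'-\varrho]$.

\subsection{Cells}

By a \emph{coordinate} we mean a projective coordinate on the line of solutions. It is holomorphic in $E$ and real for real $E$. When a perturbed potential agrees with $w_x$ near $y$, a coordinate at $y$ also applies to the perturbed solutions.

\begin{lemma}\label{l:cell}
There is $r>0$ with the following property. Let $t>0$ be sufficiently small, fix $j$, and put $D=L(E_j)^{-1}\log(1/t)$. There are sequences $q^{\rm C}_{x,y}(u)$ supported in $(y+2,y+D-2)$, and coordinates $m_{x,y}$ with $m_{x,y}(\psi^+)=0$ and $m_{x,y}(\psi^-)=\infty$, both continuous in $(x,y)$, such that:
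\begin{enumerate}
\item $q^{\rm C}$ is holomorphic in $u\in\cU_\C$ and $|q^{\rm C}|<\varrho$. For real $u$, it is real and nondecreasing in $b$.
\item Let $\Psi$ send the coordinate $m_{x,y+D}$ of a solution for $w_x+q^{\rm C}_{x,y}(u)$ to its coordinate $m_{x,y}$. In the variable $z=(E-E_j)/t$, the map $\Psi$ satisfies \textup{(C1)} and \textup{(C2)} for $E$ in the $2r$-neighborhood of $K^0$. It does so with $\delta/2$ in place of $\delta$, and with $R_1$ independent of $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y_0=y+D/2$ and normalize $\sN(y_0)=1$. Call $\mu=B/A$ the \emph{slope} of $A\psi^++B\psi^-$.

\smallskip
\emph{The bump.}
Let $p(n)=\chi_0(n-y_0)p_j(T^nx)$, where $0\le\chi_0\le1$ is a fixed continuous, compactly supported cutoff with a long plateau. By minimality, $H_{w_x+p}$ has an approximate eigenfunction at the energy $e_j(p_j)$, and hence an eigenvalue in $(E_j,e_j')$. Let $\tau_0\in(0,1)$ be the first $\tau$ for which $E_j$ is an eigenvalue of $H_{w_x+\tau p}$. Then $1/\tau_0$ is the top eigenvalue of $-p^{1/2}Gp^{1/2}$, so $\tau_0$ is continuous in $(x,y_0)$.

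By (S4) and Lemma~\ref{l:tie}, $E_j$ is the only point of $\sigma(H_{w_x+\tau_0p})$ in $K^0$. By compactness, the same holds in a fixed $3r$-neighborhood of $K^0$. We take $r$ small enough that this neighborhood avoids $\Sigma_w$, and that \eqref{e:N} and its analogue for $\psi^-$ hold there.

Crossing $\tau p$ from right to left multiplies $(A,B)^{\mathsf T}$ by a bounded unimodular matrix $M(E,\tau)$, holomorphic in both variables. The zeros of $M_{11}$ are the eigenvalues. At $(E_j,\tau_0)$, the two partial derivatives of $M_{11}$ are nonzero and have opposite signs, and $M_{12}M_{21}=-1$. To the left of the bump, the diagonal Green function equals $\psi^-\psi^++(M_{21}/M_{11})(\psi^-)^2$. The sign of its residue gives
\[
c_-:=-\frac{M_{21}}{\partial_EM_{11}}>0,\qquad
c_+:=\frac{M_{12}}{\partial_EM_{11}}=\frac{c_-}{M_{21}^2}>0
\qquad\text{at }(E_j,\tau_0).
\]

\emph{The barrier.}
Let $\chi_1\ge0$ be continuous, supported in $[\frac18,\frac38]$, with integral one. For small complex $\theta$, put $q(n)=\theta\chi_1((n-y)/D)$ and $\mathsf t=q(1+Gq)^{-1}$. The scattering solutions $\psi^\pm-G\mathsf t\psi^\pm$ show that crossing $q$ from right to left acts on slopes by
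\[
\mu\mapsto\kappa'+\frac{\Theta^{-2}\mu}{1-\kappa''\mu},\qquad
\kappa'=-\sum\psi^+\mathsf t\psi^+,\quad
\kappa''=-\sum\psi^-\mathsf t\psi^-,\quad
\Theta=\det(1+Gq).
\]
By \eqref{e:N}, both $\kappa'/\sN(y)$ and $\kappa''$ are $O(e^{-cD})$. Also $|\log\Theta|\le C|\theta|D$. Unique ergodicity and the Thouless formula give
\begin{equation}\label{e:theta}
D^{-1}\partial_\theta\log\Theta\big|_{\theta=0,\,E=E_j}
=D^{-1}\sum_n\chi_1\Bigl(\frac{n-y}D\Bigr)G(n,n)\longrightarrow-L'(E_j)\ne0 .
\end{equation}

\emph{Calibration.}
Define $\Upsilon(x,y+D)=c_+\sN(y+D)|_{E=E_j}/t$. This defines $\Upsilon$ at every position, and $\Upsilon=e^{o(D)}$ by \eqref{e:N}. Let $m_{x,y}=\Upsilon(x,y)\mu/\sN(y)$, which does not depend on the normalization of $\psi^+$. For $q^{\rm C}=q+\tau p$, we obtain
\[
\Psi(m)=O(e^{-cD})+\lambda_-\frac{M_{21}+M_{22}\lambda_+m}{\widetilde M_{11}+\widetilde M_{12}\lambda_+m},
\qquad
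\lambda_+=\frac{\sN(y+D)}{\Upsilon(x,y+D)},\quad
\lambda_-=\frac{\Upsilon(x,y)}{\sN(y)\Theta^2}.
\]
Here $\widetilde M_{1k}=M_{1k}-\kappa''M_{2k}$, and the first term does not depend on $m$. By construction, $\lambda_+(E_j)=t/c_+$.

Choose $\theta=\theta(a)$ so that $\lambda_-(E_j)=at/c_-$. This prescribes a value $o(1)$ for $D^{-1}\log\Theta$. By \eqref{e:theta}, it determines a holomorphic function $\theta(a)=o(1)$. Next choose $\tau=\tau(a,b)=\tau_0+o(1)$ so that $\widetilde M_{11}(E_j+tb)=0$. Then $\partial_b\tau>0$ for real $u$, and (1) follows.

The functions $\lambda_\pm$ are $O(e^{-cD})$, and their logarithmic derivatives in $E$ are $O(D)$. For bounded $z$, we thus have
\[
\lambda_+=(1+o(1))\frac t{c_+},\qquad
\lambda_-=(1+o(1))\frac{at}{c_-},\qquad
\widetilde M_{11}=t\,\partial_EM_{11}\,(z-b+o(1)).
\]
Hence the coefficients of $\Psi$ converge to those of $a/(b-z-m)$, which is (C1).

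Finally, let $|z|\ge R_1$. Then $|\widetilde M_{11}|\ge c|E-E_j|$. Treating $|E-E_j|\le1/D$ and $|E-E_j|>1/D$ separately gives $|\lambda_\pm|\le(C/R_1+o(1))|E-E_j|$. So (C2) holds if $R_1$ is large and then $t$ is small.
\end{proof}

From now on we fix $t<\min\{\varrho,r\}/R_1$ that works for all $j$.

\subsection{Absorbers and retuning}

Let $\cP$ be the compact space formed by the \emph{pure points} $(x,y,0)$, with $x\in X$ and $y\in\R$, and the \emph{bridges} $\{(x_\omega^-,0,\lambda):0\le\lambda\le1\}$. We identify
\[
(x,y,0)\sim(Tx,y-1,0),\qquad (x_\omega^-,0,1)\sim(x_\omega^+,0,0).
\]
For $s\in\cP$, let $W_s=w_x$ at pure points and $W_s=(1-\lambda)w_{x_\omega^-}+\lambda w_{x_\omega^+}$ on bridges.

\begin{definition}
An \emph{absorber} is a continuous family $(q_s)_{s\in\cP}$ of real sequences supported in $[y-\ell,y+\ell]$, for some $\ell\ge n_0$. Let $K\subset K^0$ be a finite union of closed intervals and points. The absorber \emph{freezes} $K$ if
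\[
F=\sigma(H_{W_s+q_s})\cap K
\]
is a finite subset of the interior of $K$ that does not depend on $s$, and $L$ is injective on $F$.
\end{definition}

Put $y_-=y-\ell-3$, and let $\phi$ be the solution decaying at $-\infty$. The quotient $\operatorname{Wr}(\phi,\psi)/\langle\phi,\psi\rangle_{y_-}$, where $\operatorname{Wr}$ is the Wronskian, is a coordinate that vanishes only at $\phi$. It is continuous on all of $\cP$, since it involves only the potential to the left of $y-n_0$. Call it the \emph{left coordinate}.

Let $g_s(E)$ be its value on the solution for $W_s+q_s$ that decays at $+\infty$. The zeros of $g_s$ near $K^0$ are simple, and they are exactly the eigenvalues.

\begin{lemma}\label{l:tune}
Let $F\subset K^0$ be finite, with $L$ injective on $F$. There are sequences $q^{\rm L}_s(\zeta)$, defined for small $\zeta\in\R^F$ and supported in a bounded interval to the left of $y_--2$, with the following properties. They are continuous in $s$, analytic in $\zeta$, and zero at $\zeta=0$. The left coordinate $\gamma_s(E,\zeta)$ of the solution for $W_s+q^{\rm L}_s(\zeta)$ decaying at $-\infty$ satisfies
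\[
\gamma_s(E,\zeta)=\zeta_E\qquad(E\in F).
\]
\end{lemma}

\begin{proof}
Normalize $\langle\phi_E,\phi_E\rangle_{y_-}=1$. A small perturbation $q$ changes the left coordinate by $\pm\sum_nq(n)\phi_E(n)^2$ to first order. The functions $\phi_E^2$, $E\in F$, are independent on the left half-line. By compactness, their Gram matrix with respect to a sufficiently long cutoff $\chi(n-y_-)$ is invertible for all $s$. Apply the inverse function theorem on the span of the sequences $\chi\phi_E^2$.
\end{proof}

After $q_s^{\rm L}(\zeta)$ is added, the eigenvalues are the zeros of $g_s-\gamma_s$. Hurwitz's theorem gives the following procedure.

\smallskip
\noindent\textbf{Retuning.} \emph{Let a continuous family of meromorphic functions have simple zeros at $F\subset\operatorname{int}K$ and no other zeros in $K$. Suppose that the functions $g_s$ of an absorber are sufficiently close to this family near $K$, in the spherical metric. Then adding $q^{\rm L}_s(\zeta)$, with $\zeta_E=g_s(E)$, produces an absorber that freezes $K$.}

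\section{The inductive step}\label{s:step}

\begin{proposition}\label{p:step}
Let $\beta\ge0$, and let an absorber freeze $K\subset\bigcup_k[E_k+\beta,e_k'-\varrho]$. Fix $j$ with $E_*:=E_j+\beta\le e_j'-\varrho$, and assume one of the following.
\begin{enumerate}[label=(\alph*)]
\item $K$ does not meet the $j$-th gap. In this case put $K'=K\cup\{E_*\}$.
\item $K$ meets the $j$-th gap in a closed interval, possibly a point, with left endpoint $E_*+t$. In this case put $K'=K\cup[E_*,E_*+t]$.
\end{enumerate}
Then there is an absorber that freezes $K'$. It differs from the given one only outside $[y-\ell,y+\ell]$, where it takes values in $[-\varrho,\beta+\varrho]$.
\end{proposition}

\begin{proof}
Let $\Omega$ be the $r$-neighborhood of $K'$. We use the variables $E$ and $z=(E-E_*)/t$ interchangeably. For real $E\in\overline\Omega$, the segment $[E-\beta,E]$ avoids $\Sigma_w$. By (S4), no operator $H_{w_x+q}$ with $0\le q\le\beta$ has spectrum in $\overline\Omega$.

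\smallskip
\noindent\emph{Step 1: Attaching a chain.}
For large $D_0$, add the ramp $\beta\min\{1,(n-y-D_0)_+\}$ to $W_s+q_s$. Starting at $y+2D_0$, place consecutive cells of Lemma~\ref{l:cell}, used at the energy $E-\beta$.

On a bridge, the backgrounds $w_{x^\pm}$ agree to the right of $n_0$. There we interpolate linearly in $\lambda$ between the two versions of each $q^{\rm C}$, and between the two versions of each $1/m$. The two versions become uniformly close as $D_0\to\infty$. Hence, for large $D_0$, we obtain a chain on $\Omega$ that depends continuously on $s\in\cP$.

Let $\mathcal T_s(E;m)$ be the left coordinate of the solution whose coordinate at $y+2D_0$ is $m$. Then
\begin{equation}\label{e:T}
\mathcal T_s(E;m)\longrightarrow g_s(E)\qquad(D_0\to\infty)
\end{equation}
in the spherical metric, uniformly for $s\in\cP$, $E\in\Omega$ and $|m|\le2$. Indeed, carried to the left through $w+\beta$, such a solution approaches the decaying one. After the ramp, it is uniformly transverse to $\psi^-$, because the ramp operator has no spectrum in $\overline\Omega$. In the next stretch of $w$, it therefore approaches $\psi^+$.

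To \emph{terminate} the chain after $N$ cells, keep the shift $\beta$ for a long further stretch and then ramp it down to zero. By the same argument, the decaying solution then has coordinate at most $\delta$ in modulus at the end of the last cell. The result is an absorber.

\smallskip
\noindent\emph{Step 2: Case \textup{(a)}.}
Use $N$ cells, all with control $(1,b)$, and terminate. Let $g_{s,b}$ be the resulting function. Near $K$ we have $|z|\ge R_0$, so $|m_0|\le1$. By \eqref{e:T}, retuning on $K$ is possible once $D_0$ is large, whatever $N$ and $b$ are. Fix such a $D_0$.

The map $s\mapsto\mathcal T_s(E_*;0)\in\R\mathbb P^1$ lifts to the universal cover. To see this, switch off $q_s$ and the ramp continuously. This deforms the map into the function $g_s(E_*)$ of $W_s$ alone. The latter avoids $0$ at pure points. On each bridge, its signed number of passages through $0$ is the spectral flow, which vanishes.

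At $z=0$ and $b=\pm3$, each cell maps $[-1,1]$ into itself. As $b$ runs through $[-3,3]$, the image of this interval turns once around $\R\mathbb P^1$. Hence $g_{s,b}(E_*)$ has a continuous lift that is bounded independently of $N$ at $b=3$, and that makes at least $N-2$ turns as $b$ varies. By Sturm comparison and analyticity, this lift is strictly monotone in $b$.

For large $N$, there is thus a continuous function $b(s)$ with $g_{s,b(s)}(E_*)=\infty$. Now retune on $K$. Since $\gamma_s$ is finite, $E_*$ is not an eigenvalue, and $K'$ is frozen.

\smallskip
\noindent\emph{Step 3: Case \textup{(b)}, discretization.}
Let $\sigma^0$ be the measure $\frac1\pi\sqrt{1-z^2}\,dz$ on $[-1,1]$, so that $|\widehat{\sigma^0}|\le1$. Let $\mathcal B$ be the set of holomorphic functions $h$ on $\Omega$ that are real on the real axis and satisfy $|h|\le\frac14$. For $h\in\mathcal B$, put
\[
m^0=\widehat{\sigma^0}+h,\qquad \zeta_E=\mathcal T_s(E;m^0(E))\quad(E\in F),
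\]
\[
\mathcal S(z;m)=\frac{\pm1}{\mathcal T_s(z;m)-\gamma_s(z,\zeta)},\qquad f^0=\mathcal S(z;m^0).
\]
The sign is chosen so that $\mathcal S$ preserves the upper half-plane for real $z$. Since $R_1$ is large, $\Im m^0\ge c\Im z$ in the upper half of $\D_4$.

The point $z=1$ is an endpoint of $K$, so it is not in $F$. By \eqref{e:T}, we can fix $D_0$ so large that $\zeta$ is small, that $f^0$ is bounded near $z=1$, and that its poles in $K$ are simple and located exactly at $F$. On $[-\frac12,1)$ we have $\Im m^0(z+i0)>0$. So $f^0$ is bounded near $[-\frac12,1]$, uniformly in $s$ and $h$. Its density $\mathfrak d(z)=\frac1\pi\Im f^0(z+i0)$ is positive on $[-\frac12,1)$, and is Lipschitz in $h$ for the uniform norms.

Partition $Z=[-\frac14,1]$ into intervals $Z_l$ of length at most $\varpi$. Choose interior points $z_l\in Z_l\setminus\{0\}$ so that $L$ is injective on the set of energies $F'=F\cup\{z_l:z_l>0\}$. These choices do not depend on $s$ or $h$. Define
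\[
\nu=\sum_l\Bigl(\int_{Z_l}\mathfrak d\Bigr)\delta_{z_l}-\mathfrak d\,\mathbf 1_Z\,dz,\qquad
f^1=f^0+\widehat\nu,\qquad m^1=\mathcal S^{-1}(z;f^1).
\]
The jumps of $f^0$ and $\widehat\nu$ across $Z$ cancel. Thus $f^1$ is meromorphic near $(-\frac14,1]$. Its poles in $K'$ are simple and located exactly at $F'$.

Outside any fixed neighborhood of $Z$, the function $\widehat\nu$ is $O(\varpi)$, with Lipschitz constant $O(\varpi)$ in $h$. Since $\mathcal S$ ranges over a compact set of M\"obius maps, it follows that there
\begin{equation}\label{e:small}
m^1-m^0=O(\varpi),\quad\text{with Lipschitz constant $O(\varpi)$ in $h$.}
\end{equation}

We claim that $\Im m^1\ge0$ in the upper half of $\D_3$ when $\varpi$ is small. Near $Z$, the function $f^1$ is the transform of a positive measure plus a holomorphic function bounded independently of $\varpi$. So $\Im f^1\ge-C\Im z$ for $\Im z>0$ there. On the other hand, for real $z$, the map $\mathcal S$ sends the disc $|m+i|\le\frac12$ into a compact subset of the lower half-plane. Hence $|m^1+i|\ge\frac12$ in the upper half of a neighborhood of $Z$ that does not depend on $\varpi$. In the rest of the half-disc, the same bound follows from \eqref{e:small}.

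Consequently $(m^1-i)/(m^1+i)$ is bounded and holomorphic in the half-disc. Its modulus is at most one almost everywhere on the diameter, where $\Im f^1\ge0$. The same holds on the semicircle, where $|\Im(m^1-m^0)|\le C\varpi\Im z$. The maximum principle proves the claim.

Therefore $m^1=\widehat\sigma+h^1$, with $\sigma\ge0$ and $h^1$ holomorphic on $\Omega$. By \eqref{e:small}, $\sigma\in\mathcal M$. Take Cauchy integrals over $|z|=3$. They show that $\widehat\sigma-\widehat{\sigma^0}$ on $|z|=R_0$, and $h^1-h$ on $\Omega$, are $O(\varpi)$ with Lipschitz constant $O(\varpi)$ in $h$.

\smallskip
\noindent\emph{Step 4: Case \textup{(b)}, realization.}
By \eqref{e:lip}, the map
\[
h\longmapsto\mathcal H(\sigma)-(h^1-h)
\]
is a contraction of $\mathcal B$ for small $\varpi$. Its fixed point is continuous in $s$ and satisfies $h^1=\mathcal H(\sigma)$. So the controls given by Proposition~\ref{p:inv} produce exactly $m_0=m^1$.

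Insert these controls and the perturbation $q^{\rm L}_s(\zeta)$, and terminate after $N$ cells. By Lemma~\ref{l:trunc}, as $N\to\infty$, the function whose zeros are the eigenvalues converges near $K'$ to $\pm1/f^1$, uniformly in $s$. The zeros of the limit in $K'$ are simple and located exactly at $F'$. For large $N$, retune on $K'$, using a reference point to the left of all previous perturbations. This freezes $K'$.
\end{proof}

Choose integers $M_j$ with $E_j+M_jt\in[e_j'-2\varrho,e_j'-\varrho]$.

\begin{corollary}\label{c:abs}
There is an absorber that freezes $K=\bigcup_j[E_j,E_j+M_jt]$ and satisfies
\[
-\varrho\le W_s+q_s-w_x\le5\eps .
\]
\end{corollary}

\begin{proof}
Put $K_k=\bigcup_j[E_j+kt,E_j+M_jt]$, omitting empty intervals, and let $k_0=\lceil4\eps/t\rceil$. Start with $q_s(n)=2\eps\chi(n-y)$, where $0\le\chi\le1$ is a cutoff equal to one on $[-n_0,n_0]$. Then $0\le W_s+q_s-w_x\le4\eps$. By (S4), this absorber freezes $K_{k_0}$, with $F=\varnothing$.

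To pass from $K_{k+1}$ to $K_k$, apply Proposition~\ref{p:step} with $\beta=kt$, once for each $j$ with $M_j\ge k$. Use case (a) if $M_j=k$ and case (b) if $M_j>k$. The successive perturbations have disjoint supports, so their sizes do not add up.
\end{proof}

\section{Initialization}\label{s:init}

We use the following theorem of Damanik and Lenz \cite[Theorems 1 and 2]{DL1}.

\smallskip
\emph{Let $\mathcal X$ be a minimal aperiodic subshift over a finite set of reals. Suppose that there are $c>0$ and an invariant probability measure such that, for infinitely many $n$, every word of length $n$ has measure at least $c/n$. Then $\mathcal X$ is uniquely ergodic, $\Sigma(\mathcal X)=\{E:L(\mathcal X,E)=0\}$, and this set has Lebesgue measure zero.}

\smallskip
Let $\Gamma=\{(n,n\alpha-p):n\in\Z,\ p\in\Z^d\}$, a lattice in $\R^{d+1}$, and write $\gamma=(n(\gamma),\be(\gamma))$. Fix a word $P$ on $d+2$ letters that contains every two-letter word. A \emph{round} is a word $PaP$, where $a$ is a letter.

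\begin{lemma}\label{l:menu}
For every $\eps'>0$, there is an alphabet $\mathcal A\subset\Gamma$ of $d+2$ letters with the following properties. Its letters satisfy $|\be(a)|\le\eps'$, and their lengths $n(a)$ lie in $[n,2n]$, with $n$ as large as we wish. Every $\gamma\in\Gamma$ with $|\be(\gamma)|\le1$ and $n(\gamma)$ large is the sum of the letters in a concatenation of rounds such that
\begin{enumerate}
\item all partial sums satisfy $|\be|\le|\be(\gamma)|+C(d)\eps'$;
\item the number of rounds of each type is the value at $\gamma$ of a fixed homomorphism $\Gamma\to\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\be(\Gamma)$ is dense in $\R^d$. Take $d$ elements of $\Gamma$ with very small, linearly independent images. Their saturation has a basis with comparably small images. Complete it to a basis $b_0,\dots,b_d$ of $\Gamma$, reducing the last vector modulo the others. All $\be(b_l)$ are then very small.

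The letters will be $a_*$ and $a_*+b_l$, $0\le l\le d$. The rounds have sums $G$ and $G+b_l$, where $G$ is a fixed positive multiple of $a_*$ plus a fixed combination of the $b_l$. By density, we may choose $a_*$ with $n(a_*)$ large and
\[
G+\sum_l\theta_lb_l=(n',0)\qquad\text{for some }\theta_l>0\text{ with }\sum_l\theta_l<1.
\]
This makes $\be(a_*)$ small too.

Extended linearly, the homomorphisms $\mu\colon\Gamma\to\Z$ take a dense set of values at $(1,0)$. Choose one with $\mu(n',0)$ close to $1$, and write
\[
\gamma=\mu(\gamma)G+\sum_lc_l(\gamma)b_l .
\]
For $\gamma$ in a narrow cone around $(1,0)$, the integers $c_l$ and $\mu-\sum_lc_l$ are positive. They are the required numbers of rounds.

By Steinitz's lemma, vectors in $\R^d$ with sum zero can be ordered so that all partial sums are at most $d$ times the largest norm. Applied to the vectors $\be(\text{round})-\be(\gamma)/\mu(\gamma)$, it gives (1).
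\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:init}]
Choose alphabets $\mathcal A_k$, $k\ge0$, with $\eps'=2^{-k}\eps_0$. Make their lengths $n_k$ grow so fast that each letter of $\mathcal A_{k+1}$ decomposes over $\mathcal A_k$.

Assign to each $a\in\mathcal A_0$ a real word of length $n(a)$ that is close to $(v(l\alpha))_{0\le l<n(a)}$, with all entries of all these words distinct. Substitution assigns a real word to each letter of each $\mathcal A_k$. By Lemma~\ref{l:menu}(1), all these words are within $\eps/4$ of $(v(l\alpha))_l$, provided $\eps_0$ is small.

Let $\mathcal X'$ be the subshift they generate. A word of length $n_k$ lies inside two consecutive level-$k$ words. It therefore occurs in every round of level-$k$ words, and so in every window of length $C(d)n_k$. This gives minimality and the frequency hypothesis. A periodic sequence would give a sum of letters with $\be=0$, which is impossible. So the theorem above applies, and $\Sigma(\mathcal X')$ is nowhere dense.

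\smallskip
\emph{Thinning the spectrum.}
We adapt an argument of Avila \cite{Av}. By compactness, there are $\beta_1,\dots,\beta_m\in(0,\eps/4)$ such that the sets $\Sigma(\mathcal X')+\beta_l$ have no common point. For large $k$, divide each level-$k$ word into $m$ nearly equal parts and add $\beta_l$ on the $l$-th part. Substitution from this level defines a new subshift $\mathcal X$, to which the theorem applies for the same reasons.

Let $E\in\Sigma(\mathcal X)$. By (S1), some sequence in $\mathcal X$ has a solution with $\sup|\psi|=1$. Take a level-$k$ word on which $|\psi|$ exceeds $\frac12$. Each of its two neighbors has a part on which the cocycle at $E$ is uniformly hyperbolic, with constants independent of $k$ and $E$. In the middle of such a part, $|\psi|\le Ce^{-cn_k}$.

Cutting off $\psi$ there shows that $E$ is within $Ce^{-cn_k}$ of a Dirichlet eigenvalue of a concatenation of three level-$k$ words. There are $O(n_k)$ such eigenvalues. So, for large $k$, the set $\Sigma(\mathcal X)$ has a neighborhood $U$ satisfying (A1). By upper semicontinuity, we can shrink $U$ so that $L(\mathcal X,\cdot)<\eta$ on $\overline U$.

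\smallskip
\emph{The step function.}
Take $k'\gg k$, and a nonempty clopen set $B\subset X_0$ that projects into a tiny neighborhood of $0\in\T^d$. For $x\in B$, let $\gamma(x)\in\Gamma$ consist of the first return time to $B$ and the small displacement at that return. Decompose $\gamma(x)$ over $\mathcal A_{k'}$, and write the resulting real word along the orbit of $x$ up to the return.

This defines a locally constant function $w$ on $X_0$ with $\|w-v\|_\infty<\eps$. Every pair of level-$k'$ words occurs in $\mathcal X$, so the hull of $w$ converges into $\mathcal X$ as $k'\to\infty$. By (S3), for large $k'$ we have $\Sigma_w\subset U$, and (A2) holds.

For (A3), fix one energy in each component of $\R\setminus U$. At every junction between level-$k'$ rounds, the potential is the same long word. For large $k'$, the unstable and stable directions at all junctions thus lie in two fixed disjoint arcs, and each round maps the unstable arc into itself. On the universal cover, a round translates this arc by a number of turns that depends only on the type of the round.

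The sequences of a cut pair agree outside an interval whose endpoints are common returns to $B$. Over this interval, the two sums of the vectors $\gamma$ coincide. By Lemma~\ref{l:menu}(2), both sequences use the same number of rounds of each type. The total numbers of turns are equal, so the spectral flow is zero.
\end{proof}

\section{Lyapunov exponent bounds and proof of Theorem~\ref{thm}}\label{s:end}

We return to the setting of Section~\ref{s:loc}. Let $q_s$, $K$ and $F$ be given by Corollary~\ref{c:abs}. Enlarging $U$ slightly, we may assume $F\cap\partial U=\varnothing$.

\subsection{The lattice of absorbers}

There are arbitrarily large real numbers $R$ such that $k\alpha_i\equiv1/R\pmod1$ for some integer $k$. For $x=(\xi,\omega)$, put
\[
\mathcal Y(x)=\{y\in\R:k\xi+y/R\in\Z\},\qquad
V_x=w_x+\sum_{y\in\mathcal Y(x)}q_{(x,y,0)}.
\]
Then $x\mapsto V_x(0)$ is continuous on $X$, and $V_x(n)=V_{T^nx}(0)$. At $x^\pm=x^\pm_\omega$, the lattice is $R\Z$.

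We join $V_{x^-}$ to $V_{x^+}$ by a path. The absorber at $y=0$ follows its bridge. For $y\in R\Z\setminus\{0\}$, let $q^\pm=q_{(x^\pm,y,0)}$. Their difference tends to zero uniformly as $|y|\to\infty$.

Let $g^\lambda$ be the function $g$ of the potential $w_{x^-}+(1-\lambda)q^-+\lambda q^+$. Then $g^0=0$ on $F$. The two backgrounds differ only near the origin, at distance at least $R-O(1)$ from the absorber. So \eqref{e:N} gives $g^1(E)=O(e^{-L(E)R})$ for $E\in F$. Set
\[
q^{\lambda,y}=(1-\lambda)q^-+\lambda q^++q^{\rm L}_{(x^-,y,0)}(\zeta),\qquad
\zeta_E=g^\lambda(E)-\lambda g^1(E).
\]
This path joins $q^-$ to $q^+$. The operator $H_{w_{x^-}+q^{\lambda,y}}$ has one eigenvalue within $O(e^{-L(E)R})$ of each $E\in F$, and no other spectrum in $K$. With $s=(x^-,0,\lambda)$, define
\[
V_{\omega,\lambda}=W_s+q_s+\sum_{y\in R\Z\setminus\{0\}}q^{\lambda,y},\qquad
\Delta_{\omega,\lambda}=V_{\omega,\lambda}-V_{x^+_\omega}.
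\]
The sequences $\Delta_{\omega,\lambda}$ are continuous in $(\omega,\lambda)$ and tend to zero at infinity, uniformly. Hence the $V_x$, together with the translates of the $V_{\omega,\lambda}$, form a hull $\cV$.

\begin{lemma}\label{l:LE}
Let $0<\eta'<\frac12\min\{\eta,\min_KL\}$, and put
\[
U'=U\cup\bigcup_{E'\in F\setminus U}\bigl\{E:|E-E'|<e^{-(L(E')-\eta')R}\bigr\}.
\]
For large $R$, we have $\Sigma(\cV)\subset U'$, and $L(\cV,\cdot)<\eta$ on $\overline{U'}$.
\end{lemma}

\begin{proof}
Each $V\in\cV$ is obtained from some $w_x$ by perturbations of bounded size and length, placed at spacing $R$. They occupy a fraction $O(1/R)$ of the sites. So (A2) and the single witnessing length in (S3) give $L(\cV,\cdot)<\eta$ on $\overline U$.

Also, $\Sigma(\cV)\subset\Sigma_w+[-2\varrho,6\eps]\subset U\cup K$. It remains to consider $E\in K\setminus U$.

Use the frame $(\psi^+,\psi^-)$ of $w_x$, normalized at each lattice point. From right to left, the transfer matrix is an alternating product of bounded matrices $M$, one for each absorber, and diagonal matrices
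\[
\diag(\Lambda,\Lambda^{-1}),\qquad \Lambda=e^{(L(E)+o(1))R}.
\]
The entry $M_{11}$ is comparable to the product of the distances from $E$ to the eigenvalues of that absorber in $K$. These eigenvalues lie within $O(e^{-L(E')R})$ of the points $E'\in F$.

If $E\notin U'$, then $|M_{11}|\ge e^{-(L(E)-\eta'/2)R}$ for every absorber. The cone $|B/A|\le e^{-L(E)R}$ is then invariant under each pair of consecutive factors, and it is expanded by at least $e^{(\eta'/2-o(1))R}$. By (S1), $E\notin\Sigma(\cV)$.

If $E$ lies in the closure of one of the added intervals, then $|M_{11}|\le e^{-(L(E)-\eta'-o(1))R}$. Split each diagonal factor into two square roots. Every block
\[
\diag(\Lambda^{1/2},\Lambda^{-1/2})\;M\;\diag(\Lambda'^{1/2},\Lambda'^{-1/2})
\]
has norm at most $e^{(\eta'+o(1))R}$. Thus $L(\cV,E)\le\eta'+o(1)<\eta$.
\end{proof}

\subsection{Removing the cut}

\begin{proof}[Proof of Proposition~\ref{p:cut}]
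Choose $R$ large, then $N$ large, and then $\tau>0$ small. In particular, the iterates $T^n([0^+,\tau]\times Y)$, $|n|\le N$, are disjoint. On these sets, define
\[
\widetilde w(T^nx)=V_x(n)+\Delta_{\omega,\xi/\tau}(n),\qquad x=(\xi,\omega)\in[0^+,\tau]\times Y .
\]
Elsewhere put $\widetilde w(x)=V_x(0)$. Since $\Delta_{\omega,1}=0$, the function $\widetilde w$ is continuous on $X$.

It has no jump between $T^nx_\omega^-$ and $T^nx_\omega^+$ for $|n|\le N$. Its jumps for $|n|>N$ tend to zero uniformly as $N\to\infty$. So, by a partition of unity, $\widetilde w$ is within $o(1)$ of a function $w'\in C(X_i,\R)$. We have $\|w'-v\|_\infty\le6\eps+o(1)<7\eps$.

As $N\to\infty$ and then $\tau\to0$, the hull of $w'$ converges into $\cV$. Indeed, a window of fixed length that meets a modified site is close to a window of some $V_{\omega,\lambda}$, and every other window is close to one of some $V_x$. By Lemma~\ref{l:LE} and (S3), we have $\Sigma_{w'}\subset U'$, and (A2) holds with $U'$. For large $R$, the added intervals are so short that (A1) also holds.

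For (A3), it suffices to test one energy $E$ in each component of $\R\setminus(U\cup F)$. We fix these energies before choosing $R$. The resolvents of $w'$ at these energies are then bounded independently of $R$, $N$ and $\tau$.

Let $(\xi,\omega^\pm)$ be a cut pair in $X_i$. Its spectral flow is locally constant in $\xi\in\T$, and hence does not depend on $\xi$. Choose $\xi\notin\Z\alpha_i$ with $k\xi$ near $\frac12$, whose orbit avoids $[0,\tau]$ for a time that tends to infinity as $\tau\to0$. Write $w_\pm$ and $w'_\pm$ for the sequences at $(\xi,\omega^\pm)$.

All absorbers, and all the modifications $\Delta$, then lie far from the origin, where the two orbits are close. By uniform continuity of $q_s$ and $\Delta$,
\[
\sup_{|n|\le R/4}|w'_\pm(n)-w_\pm(n)|=o(1),\qquad
\|(w'_+-w'_-)-(w_+-w_-)\|_\infty=o(1).
\]
The difference $w_+-w_-$ is supported in $[-n_0,n_0]$. On this interval, the Green function of $w'_-$ converges to that of $w_-$. By (S5),
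\[
\sfl_E(w'_-,w'_+)=\sfl_E(w'_-,\,w'_-+w_+-w_-)=\sfl_E(w_-,w_+)=0.\qedhere
\]
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm} and Corollary~\ref{cor}]
Let $\mathcal G_\eta$ be the open set of $\eta$-admissible functions on $\T^d$. Proposition~\ref{p:init}, followed by $d$ applications of Proposition~\ref{p:cut}, gives an element of $\mathcal G_\eta$ within $7^d\eps$ of any $v$. Hence $\mathcal G=\bigcap_{k\ge2}\mathcal G_{1/k}$ is a dense $G_\delta$ set.

Let $v\in\mathcal G$. By (A1), $\Sigma_v$ has Hausdorff dimension zero. By (A2), $L_v=0$ on $\Sigma_v$. A nonnegative upper semicontinuous function is continuous at its zeros, and $L_v$ is positive and continuous off $\Sigma_v$. This proves (1) and (3). Statement (2) follows from (S2), both on and off the spectrum.

By the Thouless formula, $L_v$ is the logarithmic potential of the density of states, a probability measure supported on $\Sigma_v$. Since it vanishes on $\Sigma_v$, it is the Green function, the capacity is one, and the measure is the equilibrium measure. Finally, the intersection of the sets $\lambda^{-1}\mathcal G$ over nonzero rational $\lambda$ is again a dense $G_\delta$ set.
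\end{proof}

\end{document}
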